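\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{question}[equation]{Question}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dimAR}{\dim_{\rm AR}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\arccosh}{arccosh}

\title[Negatively curved manifolds and conformal dimension]{On Negatively Curved Manifolds Whose Boundaries Do Not Attain Their Conformal Dimension}
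\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The boundary of a hyperbolic group attains its Ahlfors regular conformal dimension $Q>1$ exactly when it is quasisymmetric to a Loewner space. For groups with $2$-sphere boundary, Bonk and Kleiner showed that attainment is equivalent to the conclusion of Cannon's conjecture. We prove that attainment can fail for spheres of every higher dimension. For each $n\geq 4$ and $\varepsilon>0$ there is a closed Riemannian $n$-manifold with sectional curvatures in $[-1-\varepsilon,-1]$ whose sphere at infinity does not attain its conformal dimension. Without the pinching, the conformal dimension can be made arbitrarily large while the critical exponent of $\ell_p$-cohomology stays below $n-1+\varepsilon$. These spheres do not even have the combinatorial Loewner property.

The construction grafts a piece of constant curvature into a branched cover of Gromov--Thurston type. The main analytic step shows that removing sparse holes from a Loewner space lowers its conformal dimension only slightly.
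\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
A basic problem in the quasiconformal geometry of hyperbolic groups is to decide which boundaries attain their conformal dimension; see \cite{BK05,KleinerICM,BouK15}. This paper concerns the fundamental groups of closed negatively curved manifolds, the setting in which Pansu introduced the invariant \cite{Pansu}. We show that attainment can fail in every dimension $n\geq 4$, even when the curvature is almost constant. The terminology is recalled in Section \ref{sec:concepts}.

\subsection{Main theorem}
Let $M$ be a closed Riemannian $n$-manifold of negative sectional curvature. The boundary $\partial\widetilde M$ of its universal cover is an $(n-1)$-sphere, with a metric that is canonical up to quasisymmetry. If $M$ is locally symmetric, this sphere has a round or Carnot--Carath\'eodory metric. That metric minimizes dimension and is Loewner, which is the analytic basis of Mostow rigidity. By uniformization and geometrization, a minimizing metric also exists whenever $n\leq 3$. This leaves the following case of the attainment problem.

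\begin{question}\label{q:main}
Does $\partial \widetilde M$ attain its Ahlfors regular conformal dimension for every closed negatively curved manifold $M$? Does it do so at least when the curvature is close enough to $-1$?
\end{question}

For hyperbolic groups with $2$-sphere boundary, the corresponding assertion is equivalent to Cannon's conjecture \cite{BK05}. In higher dimensions the direct analogue of Cannon's conjecture is false, as the manifolds of Gromov and Thurston show \cite{GT}, but its reformulation in terms of attainment still makes sense. We answer both parts of Question \ref{q:main} in the negative.

\begin{theorem}\label{thm:main}
Let $n\geq 4$ and $\varepsilon>0$. There is a closed Riemannian $n$-manifold $M$ with sectional curvatures in $[-1-\varepsilon,-1]$ such that $\partial\widetilde M$ does not attain its Ahlfors regular conformal dimension. In particular, $\partial \widetilde M$ is not quasisymmetric to a Loewner space.
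\end{theorem}

The manifold is a branched cover of a closed hyperbolic manifold along a totally geodesic submanifold of codimension two. The proof produces two such covers and shows that at least one of them has the stated property. The first is a cyclic Gromov--Thurston cover, and we do not decide whether that one attains its conformal dimension.

If the pinching is dropped, no such alternative is needed, and the failure can be made as large as we wish. We measure it by the critical exponent $p_{\neq0}$ of continuous $\ell_p$-cohomology, which equals the conformal dimension for combinatorially Loewner boundaries.

\begin{theorem}\label{thm:gap}
Let $n\geq 4$ and $n-1<p<L<\infty$. There is a closed Riemannian $n$-manifold $M$ of negative sectional curvature with
\[
p_{\neq 0}(\pi_1M)<p \quad\text{and}\quad \dimAR(\partial\widetilde M)>L.
\]
In particular, the sphere $\partial \widetilde M$ does not have the combinatorial Loewner property.
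\end{theorem}

\subsection{Background}
Bourdon and Pajot used $\ell_p$-cohomology to find group boundaries that are not quasisymmetric to Loewner spaces \cite{BP}. The method was extended by Bourdon \cite{Bou04} and by Bourdon and Kleiner \cite{BouK15}, who obtained examples with Sierpi\'nski carpet boundary. Outside of groups, non-attainment was recently proved for the standard carpet \cite{CJQ}. On the side of manifolds, Ma recently found infinitely many quasi-isometry classes among hyperbolic fundamental groups of closed aspherical $4$-manifolds with boundary $S^3$ \cite{Ma}. To our knowledge, no hyperbolic group with sphere boundary was previously known not to attain its conformal dimension.

The closest earlier work is \cite{BouK15}, and we use its obstruction. There one forms an amalgam $A\star_CB$ in which $\partial B$ has larger conformal dimension than $\partial A$, and the cosets of $C$ in $A$ are far apart. The factor $A$ then makes $p_{\neq 0}$ small, while $B$ keeps the conformal dimension large. In our setting $A$ comes from a hyperbolic $n$-manifold, so $\partial B$ should have conformal dimension greater than $n-1$. The difficulty is that $\partial B$ is a nowhere dense subset of an $(n-1)$-sphere, and pinching forces the conformal dimension of the whole sphere to be close to $n-1$.

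\subsection{Sparse holes}
We obtain this small excess of dimension from the Loewner property itself. The tool is the following statement about metric spaces.

\begin{definition}\label{def:sparse}
Let $Z$ be a compact metric space and $\tau>0$. A closed set $\Lambda\subset Z$ has \emph{$\tau$-sparse holes} if $Z\setminus\Lambda$ is covered by a family $\cH$ of sets, called holes, with the following properties.
\begin{enumerate}
\item Each $H\in\cH$ meets $\Lambda$ and satisfies $\diam H\leq\tau\diam Z$.
\item Distinct $H,H'\in\cH$ satisfy $\min\{\diam H,\diam H'\}\leq \tau\dist(H,H')$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:holes}
Let $Z$ be a compact $Q$-Loewner space and let $p<Q$. There is $\tau>0$ with the following property. If $\Lambda\subset Z$ has $\tau$-sparse holes and embeds quasisymmetrically in a compact Ahlfors $q$-regular space, then $q\geq p$.
\end{proposition}

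Poincar\'e inequalities on complements of well-separated holes were studied in \cite{MTW,EG}, under summability conditions that leave a set of positive measure. Here $\Lambda$ may have measure zero, and we retain only a dimension bound.

Section \ref{sec:concepts} states the results that we quote and outlines the argument. The manifolds are built in Section \ref{sec:covers}. Proposition \ref{prop:holes} is proved in Section \ref{sec:holes}, which involves no groups. Section \ref{sec:lp} bounds $p_{\neq0}$, and Section \ref{sec:proof} proves the two theorems.

\section{Core concepts}\label{sec:concepts}

\subsection{Conformal dimension}
An embedding $f:(Z,d)\to (Z',d')$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
\[
\frac{d'(f(x),f(y))}{d'(f(x),f(z))}\leq\eta\left(\frac{d(x,y)}{d(x,z)}\right)\quad\text{whenever } x\neq z.
\]
A compact space is \emph{Ahlfors $Q$-regular} if it carries a measure $\mu$ with $\mu(B(x,r))\asymp r^Q$ for $0<r\leq\diam Z$. The \emph{Ahlfors regular conformal dimension} $\dimAR(Z)$ is the infimum of those $Q$ for which $Z$ is quasisymmetric to a $Q$-regular space. It is \emph{attained} if the infimum is a minimum.

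Suppose a hyperbolic group $G$ acts geometrically on a proper geodesic space $X$. We identify $\partial G$ with $\partial X$. Its visual metrics are determined by $G$ up to quasisymmetry. If $X$ is CAT$(-1)$, we use the visual metric $e^{-(\xi|\xi')_o}$, where $(\cdot|\cdot)_o$ is the Gromov product at a base point $o$. See \cite{BH} for the standard facts on CAT$(-1)$ spaces.

\subsection{Loewner condition}
For $Q>1$, a \emph{$Q$-Loewner space} will mean a compact Ahlfors $Q$-regular space satisfying the Loewner condition of Heinonen and Koskela \cite{HK}. Such a space is connected. We only need the following consequence of \cite{HK} and of the theorem of Keith and Zhong \cite{KZ}. Here $\Lip w$ is the pointwise Lipschitz constant and $w_B$ is the mean of $w$ on $B$.

\begin{theorem}\label{thm:PI}
Let $(Z,d,\mu)$ be $Q$-Loewner. For all $p<Q$ close enough to $Q$, there are $C,\lambda\geq1$ such that every Lipschitz function $w$ and every ball $B$ of radius $r$ satisfy
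\begin{equation}\label{eq:PI}
\frac1{\mu(B)}\int_B|w-w_B|\,d\mu\leq Cr\left(\frac1{\mu(\lambda B)}\int_{\lambda B}(\Lip w)^p\,d\mu\right)^{1/p}.
\end{equation}
\end{theorem}

A $Q$-Loewner space has conformal dimension $Q$, and so attains it \cite{Tyson}. Bonk and Kleiner proved a converse for group boundaries, as well as a rigidity statement.

\begin{theorem}\label{thm:BK}
Let $G$ be a hyperbolic group, and let $Z$ be an Ahlfors $Q$-regular space quasisymmetric to $\partial G$, where $Q>1$.
\begin{enumerate}
\item If $Q=\dimAR(\partial G)$, then $Z$ is $Q$-Loewner \cite[Theorem 1.3]{BK05}.
\item If $Q$ equals the topological dimension of $Z$, then $G$ acts geometrically on $\HH^{Q+1}$ \cite[Theorem 1.1]{BK02}.
\end{enumerate}
\end{theorem}

\subsection{The critical exponent}
Let $G$ be a non-elementary hyperbolic group with finite generating set $S_G$. The exponent $p_{\neq0}(G)$ is the infimum of those $p\geq 1$ for which some continuous $u:G\cup\partial G\to\R$ is non-constant on $\partial G$ and satisfies
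\[
\sum_{g\in G}\sum_{s\in S_G}|u(gs)-u(g)|^p<\infty.
\]
The combinatorial Loewner property (CLP) of \cite{KleinerICM,BouK13} is a quasisymmetry invariant that all Loewner spaces have. It enters only through the next result.

\begin{theorem}[\cite{BP,BouK13,BouK15}]\label{thm:obstruction}
If $\partial G$ has the CLP, and in particular if it is quasisymmetric to a Loewner space, then $p_{\neq0}(G)=\dimAR(\partial G)$.
\end{theorem}

\subsection{Outline of the counterexamples}
Start with a pinched Gromov--Thurston manifold that contains a totally geodesic hypersurface away from the branch locus. If its boundary does not attain its conformal dimension, we are done. Otherwise the boundary is $Q$-Loewner, and $Q>n-1$ by Theorem \ref{thm:BK}. Pass to a finite cover in which the hypersurface has a wide collar, cut along it, and insert a hyperbolic piece that also has a wide collar. This has two effects.
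\begin{enumerate}
\item \textbf{The dimension stays large.} The new boundary contains a copy of the old one with sparse holes removed. Its conformal dimension is therefore at least nearly $Q$.
\item \textbf{The critical exponent drops.} The hyperbolic piece carries a function that is constant on each of its boundary components and has $p$-integrable gradient for some $p$ close to $n-1$.
\end{enumerate}
By Theorem \ref{thm:obstruction} the new boundary is not Loewner. For Theorem \ref{thm:gap}, the first point comes instead from a thick Fuchsian building.

\section{Branched covers and grafting}\label{sec:covers}

\subsection{General notation}
Fix $n\geq4$. Let $\cO=\Z[\sqrt2]$, and equip $\R^{n+1}$, with standard basis $e_0,\dots,e_n$, with the form
\[
\langle x,y\rangle=-\sqrt2\,x_0y_0+x_1y_1+\dots+x_ny_n .
\]
We realize $\HH^n$ as $\{\langle x,x\rangle=-1,\ x_0>0\}$. A vector $a$ with $\langle a,a\rangle>0$ is called spacelike, and defines the hyperplane $P_a=a^\perp\cap\HH^n$. If the number $|\langle a,b\rangle|/\sqrt{\langle a,a\rangle\langle b,b\rangle}$ exceeds $1$, it equals $\cosh\dist(P_a,P_b)$.

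The matrices in $\mathrm{GL}_{n+1}(\cO)$ that preserve the form and $\HH^n$ make up a cocompact lattice. For an integer $\ell\geq3$, the subgroup $\Gamma(\ell)$ of matrices congruent to the identity modulo $\ell$ is torsion-free and has finite index. The following observation is classical.

\begin{lemma}\label{lem:congruence}
Let $S\subset\cO^{n+1}$ be a finite set of spacelike vectors and let $R>0$. If $\ell$ is large enough, then for all $a,b\in S$ and $\gamma\in\Gamma(\ell)$,
\[
\text{either}\quad\langle\gamma a,b\rangle=\langle a,b\rangle\quad\text{or}\quad\dist(\gamma P_a,P_b)\geq R.
\]
When $a=b$, the first alternative implies $\gamma a=a$.
\end{lemma}

\begin{proof}
The number $t=\langle\gamma a,b\rangle-\langle a,b\rangle$ lies in $\ell\cO$. The Galois conjugate of the form is positive definite and is preserved by the conjugate of $\gamma$. Hence the conjugate $\bar t$ is bounded in terms of $S$. If $t\neq0$, then $|t\bar t|\geq\ell^2$, so $|t|$ is large and the hyperplanes are far apart. The last claim is the equality case of the Cauchy--Schwarz inequality for the conjugate form.
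\end{proof}

\subsection{Definition of the covers}

\begin{definition}
A \emph{configuration} is a finite set $S\subset\cO^{n+1}$ of spacelike vectors, each with a \emph{type} in $\{0,1,2,3,4\}$, such that:
\begin{enumerate}
\item The $P_a$, $a\in S$, are the hyperplanes of the faces of a convex polyhedron $\Omega_0$, and any two of them are orthogonal or at positive distance.
\item Hyperplanes of equal type are disjoint.
\item Exactly one vector $z$ has type $0$, and $T:=P_z$ is disjoint from the other hyperplanes.
\end{enumerate}
\end{definition}

Given a configuration, fix a large open ball that meets every non-empty intersection of faces of $\Omega_0$. Fix $R$ larger than its diameter, and take $\ell$ as in Lemma \ref{lem:congruence}. Give the hyperplane $\gamma P_a$, for $\gamma\in\Gamma(\ell)$, the type of $a$. By the lemma these hyperplanes form a locally finite family, and any two of them are orthogonal or at positive distance. Those of equal type are disjoint, and those of type $0$ are disjoint from all others. Only the original $P_a$ meet the ball.

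Let $\Omega$ be the closure of the complementary component that agrees with $\Omega_0$ in the ball. It is a right-angled polyhedron. Its stabilizer $\Gamma$ in $\Gamma(\ell)$ acts on it freely and cocompactly, and preserves types.

Let $k\geq1$. For distinct types $i,j$, put $m_{ij}=2k$ if $\{i,j\}$ is $\{1,2\}$ or $\{3,4\}$, and $m_{ij}=2$ otherwise. Let $\Phi_k$ be the finite Coxeter group with these exponents and one generator for each type that occurs. Let $W_k$ be the Coxeter group with one generator $s_F$ for each face $F$ of $\Omega$, and the relation $(s_Fs_{F'})^{m_{ij}}=1$ for each pair of adjacent faces of types $i,j$. The reflection construction \cite{Davis} gives a simply connected manifold
\[
X_k=(W_k\times\Omega)/\!\sim,\qquad (w,x)\sim(ws_F,x)\ \text{ for } x\in F.
\]
We give it the length metric induced from $\Omega$. The group $\widehat G_k=W_k\rtimes\Gamma$ acts geometrically on $X_k$. It maps onto $\Phi_k$ by killing $\Gamma$ and recording types. The kernel $G_k$ acts freely, and
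\[
M_k:=X_k/G_k
\]
is a closed manifold, glued from $|\Phi_k|$ copies of $\Omega/\Gamma$.

We have $X_1=\HH^n$, so $M_1$ is hyperbolic. The natural map $M_k\to M_1$ is a branched cover. The metric on $M_k$ is hyperbolic except along the corners of types $\{1,2\}$ and $\{3,4\}$, where the cone angle is $2\pi k$. Every space of directions is a spherical join of a round sphere, possibly empty, with at most two circles of length $2\pi k$. Such a join is CAT$(1)$, so $X_k$ is CAT$(-1)$ by the link condition \cite[Chapter II.5]{BH}. We always use these singular metrics, except in Subsection \ref{subsec:riem}.

\subsection{Examples}
In both examples, the hyperplanes of nonzero type bound a polyhedron whose limit set has non-empty interior. The directions of vectors in $\cO^{n+1}$ are dense. We can therefore choose $z$ so that $P_z$ lies inside that polyhedron, as far from its faces as we like.

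\begin{example}\label{ex:cyclic}
Let $e_1$ have type $1$ and $e_2$ have type $2$. Given $R_0>0$, choose $z$ with $P_z$ at distance at least $R_0$ from $P_{e_1}$ and $P_{e_2}$, and take $R\geq R_0$. Then $M_k$ is a $k$-fold cyclic branched cover of $M_1$, as in \cite{GT}. Non-adjacent faces of $\Omega$ are at least $R_0$ apart. Hence the singular locus has an embedded tubular neighborhood of radius $R_0/2$, which avoids the faces of type $0$.
\end{example}

\begin{example}\label{ex:hexagon}
In the plane $\HH^2=\{x_3=\dots=x_n=0\}$, choose three lines at positive distances from one another, none separating the other two, with normal vectors $a_1,a_3,a_5\in\cO^3$. Their common perpendiculars are found by solving linear equations, so they have normal vectors $a_2,a_4,a_6\in\cO^3$. The six lines bound a right-angled hexagon $\Pi$. Give type $1$ to $a_1,a_3,a_5$, type $2$ to $e_3$, type $3$ to $a_2,a_4,a_6$, and type $4$ to $e_4$. Add a vector $z$ of type $0$, and take the ball in the construction large enough to contain $\Pi$.
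\end{example}

\subsection{Basic properties}
The first lemma is due to Gromov and Thurston \cite{GT}; see also \cite[Section 2]{Kap}. We include their argument because our faces may be disconnected in the quotient.

\begin{lemma}\label{lem:nothyp}
In Example \ref{ex:cyclic}, if $k\geq2$, then $G_k$ does not act geometrically on $\HH^n$.
\end{lemma}

\begin{proof}
Let $C$ be the double of $\Omega/\Gamma$ along its faces of type $0$. Then $M_k$ consists of $4k$ copies of $C$, glued in a cycle alternately along the faces of types $1$ and $2$. Let $\widetilde C\subset X_k$ be a lift of $C$. For a face $F$ of $\widetilde C$, let $s_F$ be the reflection of $X_k$ in $F$. Its mirror is a convex copy of $\HH^{n-1}$. Let $U_F$ be the closed side of the mirror that contains $\widetilde C$.

Suppose $G_k$ acts geometrically on $\HH^n$. By Mostow rigidity the action extends to $\widehat G_k$. Let $h:\partial X_k\to\partial\HH^n$ be the equivariant homeomorphism. The fixed set of $s_F$ at infinity is an $(n-2)$-sphere, so $s_F$ acts on $\HH^n$ as a reflection. Let $U_F^*\subset\HH^n$ be the half-space with limit set $h(\partial U_F)$.

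If $F$ and $F'$ are not adjacent, the sides opposite to $U_F$ and $U_{F'}$ have disjoint limit sets. Hence the sides opposite to $U_F^*$ and $U_{F'}^*$ are disjoint. If $F$ and $F'$ are adjacent, then $U_F\cap U_{F'}$ is a fundamental sector for the dihedral group $\langle s_F,s_{F'}\rangle$ of order $4k$. Hence $U_F^*\cap U_{F'}^*$ has angle $\pi/2k$. Thus $\widetilde C^*=\bigcap_FU_F^*$ is a convex polyhedron with the same pattern of faces as $\widetilde C$, and with angles $\pi/2k$. It is a fundamental domain for the group generated by the $s_F$, so $C^*=\widetilde C^*/\pi_1C$ is compact.

The centralizer of $s_F$ acts cocompactly on the mirrors of $s_F$ in $X_k$ and in $\HH^n$. Since $n-1\geq3$, Mostow rigidity shows that $h$ is induced on these mirrors by an isometry. This isometry maps $F$ to the corresponding face of $\widetilde C^*$. The isometries of adjacent faces agree on the common corner, since both are induced by $h$. We obtain a face-by-face isometry $\partial C\to\partial C^*$. As $\widetilde C$ and $\widetilde C^*$ are convex, it extends to a homotopy equivalence $C\to C^*$ relative to the boundary.

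Now glue two copies of $C$, followed by $2k$ copies of $C^*$, in a cycle, alternately along the faces of types $1$ and $2$. The total angle around the corner is $2\cdot\frac\pi2+2k\cdot\frac\pi{2k}=2\pi$, so the result is a closed hyperbolic manifold. Shifting the pieces by two places is a self-homotopy equivalence, and so it is homotopic to an isometry. Each face of a lifted piece is the convex hull of its limit set. A lift of the isometry therefore maps two adjacent faces of a copy of $\widetilde C$ to two adjacent faces of a copy of $\widetilde C^*$. This gives $\pi/2=\pi/2k$, a contradiction.
\end{proof}

Let $I_{6,m}$ denote Bourdon's building, the unique simply connected complex of right-angled hexagons in which every vertex link is the complete bipartite graph $K_{m,m}$. For $m\geq3$, Bourdon \cite{Bou97} proved that every quasisymmetric image of $\partial I_{6,m}$ has Hausdorff dimension at least
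\begin{equation}\label{eq:bourdon}
1+\frac{\log(m-1)}{\arccosh2}.
\end{equation}

\begin{lemma}\label{lem:building}
In Example \ref{ex:hexagon}, if $k\geq 2$, then each component of $X_k\setminus\widehat G_kT$ contains a convex set quasi-isometric to $I_{6,2k}$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the orbit of $\Pi$ under the group generated by the reflections in the eight faces of $\Omega$ that meet $\Pi$. The reflections in $P_{e_3}$ and $P_{e_4}$ fix $\Pi$. Each side of $\Pi$ lies in a singular corner, and belongs to $2k$ hexagons of $\Delta$, with angle $\pi$ between consecutive ones.

At a vertex of $\Pi$, the space of directions is the join of $S^{n-5}$, empty if $n=4$, with two circles of length $2\pi k$. The directions of $\Delta$ form the join of two $\pi$-separated sets of $2k$ points, one in each circle. This join is $\pi$-convex and is the graph $K_{2k,2k}$. Thus $\Delta$ is closed, connected and locally convex, and hence convex. In particular it is simply connected, so it is isomorphic to $I_{6,2k}$ as a complex. Since its cells are congruent, the isomorphism is a quasi-isometry.

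Finally, $\Delta$ avoids $\widehat G_kT$. Every component of $X_k\setminus \widehat G_kT$ contains a translate of $\Pi$, and so it contains a translate of $\Delta$.
\end{proof}

\subsection{Grafting}
Let $\Gamma_T$ be the stabilizer of $T$ in $\Gamma$. It is also the stabilizer of $T$ in $G_k$. Thus the same closed hyperbolic manifold $T/\Gamma_T$ lies in every $M_k$, as a two-sided totally geodesic hypersurface away from the singular locus. We give it a wide collar by Long's centralizer argument \cite{Long}.

\begin{lemma}\label{lem:collar}
For all $k\geq1$ and $D>0$ there is a finite index subgroup of $G_k$ that contains $\Gamma_T$, and whose translates of $T$ are pairwise at distance at least $D$.
\end{lemma}

\begin{proof}
We first show that $\widehat G_k$ is residually finite. An element outside $W_k$ survives in a finite quotient of $\Gamma$. Let $1\neq w\in W_k$, and write $w$ using the generators of a finite set $\mathcal F$ of faces. Apply Lemma \ref{lem:congruence} to normal vectors of these faces. We get a normal subgroup $\Gamma'=\Gamma\cap\Gamma(\ell')$ with the following property: if $F,F'\in\mathcal F$, $\gamma\in\Gamma'$ and $\gamma F$ meets $F'$, then the normals of $\gamma F$ and $F'$ have the same inner product as those of $F$ and $F'$.

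In a right-angled polyhedron, two faces are adjacent whenever their hyperplanes meet. Hence $\gamma F=F'$ implies $F=F'$, and if $\gamma F$ is adjacent to $F'$, then so is $F$. So $\mathcal F$ embeds as a full subgraph in the quotient by $\Gamma'$ of the adjacency graph of faces. This quotient is a finite graph, labeled by the $m_{ij}$, and it defines a finitely generated Coxeter group $W'$. The natural map $\widehat G_k\to W'\rtimes(\Gamma/\Gamma')$ is injective on the subgroup generated by $\mathcal F$. Its target is finitely generated and linear, hence residually finite. So $w$ survives in a finite quotient.

Let $s\in\widehat G_k$ be the reflection with mirror $T$. It commutes with $\Gamma_T$, and with no other element of $G_k$. Since $T/\Gamma_T$ is compact, the elements $g\in G_k\setminus\Gamma_T$ with $\dist(gT,T)<D$ form finitely many double cosets $\Gamma_Tg_i\Gamma_T$. Choose a finite index normal subgroup $N$ of $\widehat G_k$, contained in $G_k$, that contains none of the commutators $[g_i,s]$. Every element of $\Gamma_TN$ commutes with $s$ modulo $N$. Hence $\Gamma_TN$ contains no $g_i$, and it is the required subgroup.
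\end{proof}

\begin{definition}
Take the finite covers of $M_k$ and of $M_1$ given by Lemma \ref{lem:collar}. Cut each along its copy of $T/\Gamma_T$. Glue the positive side of each cut to the negative side of the other, using the identity of $T/\Gamma_T$. The \emph{grafted manifold} $M_{k,D}$ is a connected component of the result. We denote its fundamental group by $G_{k,D}$ and its universal cover by $X_{k,D}$.
\end{definition}

The manifold $M_{k,D}$ is closed and is again a branched cover of $M_1$. It has the same local models as $M_k$, so $X_{k,D}$ is CAT$(-1)$. The lifts of the gluing hypersurfaces divide $X_{k,D}$ into closed convex pieces, and each such lift separates $X_{k,D}$. Both of the following kinds of pieces occur.
\begin{itemize}
\item A \emph{hyperbolic piece} is isometric to a region of $\HH^n$ bounded by infinitely many hyperplanes, pairwise at distance at least $D$.
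\item A \emph{branched piece} is isometric to a region of $X_k$ bounded by translates of $T$, pairwise at distance at least $D$.
\end{itemize}

\subsection{Riemannian metrics}\label{subsec:riem}
We smooth the singularities by the warping of \cite{GT}, applied twice where two singular loci cross.

\begin{lemma}\label{lem:smooth}
Let $k\geq2$. The manifolds $M_k$ and $M_{k,D}$ carry smooth Riemannian metrics of negative sectional curvature. In Example \ref{ex:cyclic}, if $R_0$ is large enough in terms of $k$ and $\varepsilon$, the curvatures can be taken in $[-1-\varepsilon,-1]$ for every $D$.
\end{lemma}

\begin{proof}
Let $r_1$ and $r_2$ be the distances to the singular loci of types $\{1,2\}$ and $\{3,4\}$. For a small $\varrho>0$, in the region where $r_1,r_2<\varrho$ the singular metric has the local form
\[
g_B+\sinh^2(r_1)\,d\theta_1^2+\sinh^2(r_2)\,d\theta_2^2,\qquad\theta_i\in\R/2\pi k\Z.
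\]
Here $g_B$ is the metric of a quadrant $B\subset\HH^{n-2}$, and $r_1,r_2$ are the distances to its two orthogonal walls. Where only one $r_i$ is less than $\varrho$, there is a single angular term and $B$ is a half-space of $\HH^{n-1}$.

In each angular term replace $\sinh$ by a smooth function $f$, equal to $k^{-1}\sinh r$ near $0$ and to $\sinh r$ for $r\geq\varrho/2$. In the coordinates $\theta_i/k\in\R/2\pi\Z$, the new metric differs from the hyperbolic metric by angular terms that vanish near their respective axes. It is therefore smooth.

Put $f_i=f(r_i)$. By the warped product formulas, the curvature operator is block diagonal for the splitting
\[
\Lambda^2TB\oplus(TB\wedge\partial_{\theta_1})\oplus(TB\wedge\partial_{\theta_2})\oplus\R\,\partial_{\theta_1}\wedge\partial_{\theta_2},
\]
with blocks $-\mathrm{Id}$, $-\Hess f_1/f_1$, $-\Hess f_2/f_2$ and $-g_B(\nabla f_1,\nabla f_2)/(f_1f_2)$. On $B$ we have
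\[
\Hess r_i=\tanh(r_i)(g_B-dr_i^2),\qquad g_B(\nabla r_1,\nabla r_2)=\tanh r_1\tanh r_2.
\]
With $\omega(r)=f'(r)\tanh(r)/f(r)$, the eigenvalues are therefore
\[
-1,\qquad -f''(r_i)/f(r_i),\qquad-\omega(r_i),\qquad-\omega(r_1)\omega(r_2).
\]
Both $f''/f$ and $\omega$ equal $1$ near $0$. Since $t/k<\sinh t<t\cosh t$ for $t=\varrho/2$, we can choose $f$ with $f''>0$ on $(0,\infty)$. Then all the eigenvalues are bounded above by a negative constant.

In Example \ref{ex:cyclic} there is only one singular locus, and we may take $\varrho=R_0/2$. Let $f=e^{\psi}\sinh$, where $\psi=-\log k$ on $[0,1]$ and $\psi=0$ on $[\varrho/2,\infty)$. For large $R_0$ we can make $\psi'$ and $\psi''$ uniformly small. Then
\[
f''/f=1+2\psi'\coth r+(\psi')^2+\psi''\quad\text{and}\quad \omega=1+\psi'\tanh r
\]
are uniformly close to $1$. Rescaling the metric finishes the proof.
\end{proof}

\section{Loewner spaces with sparse holes}\label{sec:holes}

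We pass from a function at a fine scale to one at a coarser scale by taking medians, using only points that are far from all large holes. The Poincar\'e inequality with exponent $p<Q$ shows that this cannot increase the discrete $p$-energy. At each step at most one small ball has to be avoided.

\begin{proof}[Proof of Proposition \ref{prop:holes}]
Normalize $\diam Z=1$. Increasing $p$ only strengthens the claim, so we may assume that \eqref{eq:PI} holds. Put $K=20\lambda$. We will choose $\sigma\in(0,1/10)$ small, then $\delta\in(0,\sigma/K)$ small, and finally
\begin{equation}\label{eq:tau}
0<\tau<\frac{\sigma\delta}{2K}.
\end{equation}
In Steps 1--3 the constants $c,C,C_1$ depend only on $Z$ and $p$.

\smallskip
\emph{Step 1: good points.}
Let $r_j=\delta^j/30$, and let $N_j\subset Z$ be a maximal $r_j$-separated set. For $x,x'\in N_j$ write $x\sim x'$ if $d(x,x')\leq4r_j$. Call $x\in N_j$ \emph{good} if no hole of diameter at least $\sigma r_j$ meets $B(x,Kr_j)$. By \eqref{eq:tau}, all points of $N_0$ are good.

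Let $x\in N_j$ be good and write $r=r_j$. We claim that there is $z\in Z$ such that
\begin{equation}\label{eq:oneball}
\text{every point of } N_{j+1}\cap B(x,Kr/2)\setminus B(z,2\sigma r)\text{ is good.}
\end{equation}
Indeed, suppose $y\in N_{j+1}\cap B(x,Kr/2)$ is not good. Then a hole $H$ with $\diam H\geq\sigma\delta r$ meets $B(y,K\delta r)\subset B(x,Kr)$. Two distinct holes of this kind would give $\sigma\delta r\leq 2K\tau r$, contrary to \eqref{eq:tau}. So $H$ does not depend on $y$. Since $x$ is good, $\diam H<\sigma r$. As $K\delta\leq\sigma$, any $z\in H$ satisfies \eqref{eq:oneball}. If there is no such $y$, any $z$ will do.

By Ahlfors regularity, every ball of radius $r$ contains at least $c\delta^{-Q}$ points of $N_{j+1}$, while $B(z,5\sigma r)$ contains at most $C\sigma^Q\delta^{-Q}$ of them. We require
\begin{equation}\label{eq:count}
C\sigma^Q\leq c/4.
\end{equation}
In particular, $B(x,r)$ contains good points of $N_{j+1}$.

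\smallskip
\emph{Step 2: medians.}
Let $u:\Lambda\to\R$ be a function and let $J\geq 1$. For each good $y\in N_J$ choose $\hat y\in\Lambda$ with $d(y,\hat y)\leq r_J$. This is possible, since either $y\in\Lambda$, or $y$ lies in a hole that has diameter less than $\sigma r_J$ and meets $\Lambda$. Put $v_J(y)=u(\hat y)$.

For $j=J-1,\dots,0$ and good $x\in N_j$, let $v_j(x)$ be the lower median of the values of $v_{j+1}$ at the good points of $N_{j+1}\cap B(x,r_j)$. Define
\[
E_j=\sum_{\substack{x,x'\in N_j\text{ good}\\x\sim x'}}|v_j(x)-v_j(x')|^p.
\]

\smallskip
\emph{Step 3: we have $E_j\leq E_{j+1}$.}
Let $x\sim x'$ be good points of $N_j$ with $a:=v_j(x)<b:=v_j(x')$. Write $r=r_j$ and $B=B(x,6r)$, and take $z$ as in \eqref{eq:oneball}. Let $E_{j+1}(x)$ be the part of the sum $E_{j+1}$ over pairs in $B(x,Kr)$.

For $y\in N_{j+1}$ put
\[
\psi_y=\bigl(\dist(\cdot,N_{j+1})+\delta r/2-d(\cdot,y)\bigr)_+,\qquad\varphi_y=\psi_y\Big/\sum_{y'}\psi_{y'}.
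\]
This is a partition of unity. Each $\varphi_y$ is $C/(\delta r)$-Lipschitz, vanishes outside $B(y,3\delta r/2)$, and equals $1$ on $B(y,\delta r/4)$. For good $y$, let $t_y$ be the truncation of $v_{j+1}(y)-a$ to $[0,b-a]$. For the other $y$, let $t_y=0$. Set
\[
v=\sum_yt_y\varphi_y,\qquad\chi=\min\left\{1,\left(\frac{d(\cdot,z)}{\sigma r}-3\right)_+\right\},\qquad w=\chi v.
\]

Let $\xi\in\lambda B\setminus B(z,3\sigma r)$. By \eqref{eq:oneball}, all points of $N_{j+1}\cap B(\xi,2\delta r)$ are good. If $y$ is one of them, then
\[
\Lip v(\xi)\leq\frac C{\delta r}\max_{y'\in N_{j+1}\cap B(\xi,2\delta r)}|v_{j+1}(y)-v_{j+1}(y')|.
\]
Also $\Lip w\leq\chi\Lip v+(b-a)\Lip\chi$. Integrating gives
\begin{equation}\label{eq:upper}
\int_{\lambda B}(\Lip w)^p\,d\mu\leq C(\delta r)^{Q-p}E_{j+1}(x)+C(\sigma r)^{Q-p}(b-a)^p.
\end{equation}

On the other hand, by \eqref{eq:oneball} and \eqref{eq:count}, each of $B(x,r)$ and $B(x',r)$ contains at least $\frac34c\delta^{-Q}$ good points of $N_{j+1}$. At least half of those in $B(x,r)$ have $t_y=0$, and at least half of those in $B(x',r)$ have $t_y=b-a$. After we discard the points in $B(z,5\sigma r)$, at least $\frac18c\delta^{-Q}$ of each kind remain. For these points, $w=t_y$ on the disjoint balls $B(y,\delta r/4)\subset B$. Hence $w$ takes each of the values $0$ and $b-a$ on a subset of $B$ of measure at least $\mu(B)/C$. Now \eqref{eq:PI} and \eqref{eq:upper} give
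\[
(b-a)^p\leq C_1\delta^{Q-p}E_{j+1}(x)+C_1\sigma^{Q-p}(b-a)^p.
\]

Fix $\sigma$ so that \eqref{eq:count} holds and $C_1\sigma^{Q-p}\leq1/2$, and absorb the last term. Each $x$ has boundedly many neighbors, and the balls $B(x,Kr_j)$ have bounded overlap. Summing gives $E_j\leq C\delta^{Q-p}E_{j+1}$. Fix $\delta$ with $C\delta^{Q-p}\leq1$. We conclude that
\begin{equation}\label{eq:monotone}
E_0\leq E_J\quad\text{for every } u \text{ and every } J.
\end{equation}

\smallskip
\emph{Step 4: conclusion.}
Suppose that $\Lambda$ embeds $\eta$-quasisymmetrically in a compact $q$-regular space $(Z',d')$ with $q<p$. We regard $\Lambda$ also as a subset of $Z'$. Choose $x_0,x_1\in N_0$ with $d(x_0,x_1)\geq1/2$. The sets $\Lambda_i=\{\xi\in\Lambda:d(\xi,x_i)\leq2r_0\}$ are compact, non-empty and disjoint. Apply Step 2 to $u=\dist_{d'}(\cdot,\Lambda_0)$.

Each $v_0(x)$ is the value of $u$ at a point within distance $r_0+\dots+r_J\leq2r_0$ of $x$. Thus $v_0(x_0)=0$ and $v_0(x_1)\geq\dist_{d'}(\Lambda_0,\Lambda_1)>0$. The finite graph $(N_0,\sim)$ is connected because $Z$ is. So $E_0$ has a positive lower bound independent of $J$.

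It remains to show that $E_J\to0$, which contradicts \eqref{eq:monotone}. For a pair $e=(y,y')$ of good neighbors in $N_J$, let $s_e=d'(\hat y,\hat y')$. Then $E_J\leq\sum_es_e^p$, and we may ignore the pairs with $s_e=0$. Since $d(\hat y,\hat y')\leq6r_J$, quasisymmetry shows that
\[
\xi\in\Lambda\ \text{ and }\ d'(\hat y,\xi)<s_e/\eta(6)\quad\Longrightarrow\quad d(\hat y,\xi)<r_J.
\]
Let $B_e\subset Z'$ be the ball with center $\hat y$ and radius $s_e/(2\eta(6))$. Among the balls $B_e$ containing a given point, consider a largest one. The centers of all the others lie within $d$-distance $r_J$ of its center, so there are boundedly many of them. By $q$-regularity, $\sum_es_e^q$ is therefore bounded independently of $J$. Finally, $\max_es_e\to0$ by uniform continuity. Since $p>q$, we get $E_J\to0$.
\end{proof}

\section{The critical exponent of grafted manifolds}\label{sec:lp}

The next proposition is an instance of the construction of Bourdon and Kleiner \cite{BouK15}, which builds on \cite{Bou04}. In hyperbolic space it has a short direct proof.

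\begin{proposition}\label{prop:lp}
For every $p>n-1$ there is $D_0=D_0(n,p)$ such that $p_{\neq0}(G_{k,D})<p$ for all configurations, all $k$ and all $D\geq D_0$.
\end{proposition}

\begin{proof}
Let $A\subset X_{k,D}$ be a hyperbolic piece. Place it in the upper half-space model, with height coordinate $x_n$, so that one boundary hyperplane is the unit hemisphere, $A$ lies below it, and a second boundary hyperplane is centered at $0$. The boundary hyperplanes other than the unit hemisphere bound disjoint Euclidean half-balls $B_i$. Let these have centers $c_i$ and radii $\rho_1\geq\rho_2\geq\cdots$, so that $\rho_i\to 0$.

Put $\kappa=2\cosh(D/2)-2$ and assume $\kappa\geq8$. If $i<j$ and the Euclidean gap between $B_i$ and $B_j$ is $t\rho_j$, then
\[
\cosh D\leq\frac{|c_i-c_j|^2-\rho_i^2-\rho_j^2}{2\rho_i\rho_j}\leq1+\frac{t(t+4)}2,
\]
so $t\geq\kappa$. If the gap between $B_i$ and the unit hemisphere is $t\rho_i$, then $\cosh D\leq(1+\rho_i^2-|c_i|^2)/(2\rho_i)\leq1+t$, and again $t\geq\kappa$. In particular $\rho_1\leq1/\kappa$.

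\smallskip
\emph{A function on $A$.}
Let $2B_i$ be the closed half-ball with center $c_i$ and radius $2\rho_i$. Let $h_i$ be the map that is the identity outside $2B_i$, and inside it moves points radially from distance $r$ to distance $2(r-\rho_i)_+$ from $c_i$. It is $2$-Lipschitz, collapses $B_i$ to $c_i$, and moves points by at most $\rho_i$.

Consider $h_1\circ\dots\circ h_m$ at a point $x$ with $0<x_n\leq1$. Call $i$ \emph{active} if $h_{i+1}\circ\dots\circ h_m(x)\in2B_i$. If $i<j$ are consecutive active indices, then $2B_i$ meets $2B_j$, so $\kappa\rho_j\leq2\rho_i$. The point $x$ itself lies in $2B_j$ for the largest active $j$. Hence, if there are $a$ active indices, then $x_n\leq(2/\kappa)^a$. The local Lipschitz constant of the composition at $x$ is therefore at most
\[
2^a\leq x_n^{-\beta},\qquad\text{where }\ \beta=\frac{\log2}{\log(\kappa/2)}\leq\frac12.
\]
Moreover, $x$ is moved by at most $\kappa^{-1}\sum_{l\geq0}(2/\kappa)^l\leq1/6$.

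Locally in the open half-space the compositions are independent of $m$ for large $m$. Let $h$ be their limit, and put $f=\min\{1,(2-2|h|)_+\}$. For $j>i$ the map $h_j$ is the identity on $B_i$, so $f$ is constant on each boundary hyperplane of $A$. It equals $0$ on and above the unit hemisphere, and $1$ on the second hyperplane centered at $0$. Its Euclidean gradient is at most $2x_n^{-\beta}$. So $f$ is H\"older continuous in the Euclidean metric, and its hyperbolic gradient is at most $2x_n^{1-\beta}$.

\smallskip
\emph{Extension to $X_{k,D}$.}
Each component of $X_{k,D}\setminus A$ is attached to a single boundary hyperplane of $A$. Hence $f|_A$ extends to a continuous function $F$ on $X_{k,D}$ that is constant on each such component. Fix $o\in A$. If a geodesic $[x,y]$ misses $A$, then $F(x)=F(y)$. Otherwise it meets $A$ in a segment $[x',y']$, and
\begin{equation}\label{eq:segment}
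F(x)-F(y)=f(x')-f(y').
\end{equation}
If $(x|y)_o$ is large, this segment is far from $o$, and so it has small Euclidean diameter. Thus $F$ extends continuously to $\partial X_{k,D}$. It takes both values $0$ and $1$ there.

Let $S_G$ be a finite generating set of $G_{k,D}$. For $g\in G_{k,D}$ and $s\in S_G$ such that $[go,gso]$ meets $A$, choose a highest point of the intersection. These segments have bounded length, and the action is geometric. So the hyperbolic unit balls about the chosen points have bounded overlap. They lie in the Euclidean ball $\{|x|\leq 3\}$, and $x_n$ varies by a bounded factor on each. By \eqref{eq:segment} and the gradient bound, for $q\geq1$,
\[
\sum_{g}\sum_{s}|F(gso)-F(go)|^q\lesssim\int_{\{|x|\leq 3,\ x_n>0\}}x_n^{(1-\beta)q-n}\,dx.
\]
The integral is finite when $(1-\beta)q>n-1$. Hence $p_{\neq0}(G_{k,D})\leq(n-1)/(1-\beta)$, and $\beta\to0$ as $D\to\infty$.
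\end{proof}

\section{Proof of main theorem}\label{sec:proof}

\subsection{Limit sets of branched pieces}

\begin{lemma}\label{lem:sparse}
Let $d$ be a metric on $\partial X_k$ that is quasisymmetrically equivalent to a visual metric, and let $\tau>0$. If $D$ is large enough, every branched piece of $X_{k,D}$ is isometric to a convex set $B\subset X_k$ whose limit set $\Lambda$ has $\tau$-sparse holes in $(\partial X_k,d)$.
\end{lemma}

\begin{proof}
Realize the piece as a region $B\subset X_k$ bounded by translates of $T$. Each of them bounds a closed convex half-space $U$ on the side away from $B$, and these half-spaces are pairwise at distance at least $D$. Moving a distance $D/2$ perpendicularly away from one of them gives a point of $B$ at distance at least $D/2$ from all of them. Fix a base point $o\in X_k$. After translating $B$ by $G_k$, and for $D$ large, we may assume that $o\in B$ and that $\dist(o,U)\geq D/2-\diam M_k$ for all $U$.

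The holes are the limit sets $\partial U$. Each of them meets $\Lambda$. They cover $\partial X_k\setminus\Lambda$, because a ray from $o$ that leaves $B$ stays in one half-space from then on.

Let $d_o$ be the visual metric at $o$. In what follows $C$ is a universal constant. Let $t=\dist(o,U)$ and $\xi\in\partial U$. By convexity and thinness of triangles, the ray from $o$ to $\xi$ is at time $t$ within $C$ of the point of $U$ nearest to $o$, and it stays within $C$ of $U$ afterwards. In particular,
\[
\diam_{d_o}\partial U\leq Ce^{-t}.
\]
Now let $U'\neq U$ with $t'=\dist(o,U')\geq t$, and let $\xi'\in\partial U'$. At time $t'$ the rays to $\xi$ and $\xi'$ are at least $D-2C$ apart. For large $D$ this gives $(\xi|\xi')_o\leq t'-D/2+C$, and hence
\[
\diam_{d_o}\partial U'\leq Ce^{-D/2}\dist_{d_o}(\partial U,\partial U').
\]
If the identity from $d_o$ to $d$ is $\eta$-quasisymmetric, it follows that
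\[
\diam_d\partial U'\leq2\eta(Ce^{-D/2})\dist_d(\partial U,\partial U').
\]
The $d$-diameters of the holes also tend to $0$ uniformly as $D\to\infty$. Both conditions of Definition \ref{def:sparse} follow.
\end{proof}

\subsection{Proofs of main theorems}
We first state the general form of the alternative behind Theorem \ref{thm:main}.

\begin{theorem}\label{thm:general}
Fix a configuration and $k\geq2$. Suppose that $\partial X_k$ is quasisymmetric to a $Q$-Loewner space with $Q>n-1$. Then for all large $D$,
\[
p_{\neq0}(G_{k,D})<\dimAR(\partial X_{k,D}).
\]
For such $D$, the sphere $\partial X_{k,D}$ does not have the CLP and does not attain its conformal dimension.
\end{theorem}

\begin{proof}
Give $\partial X_k$ the Loewner metric, fix $p\in(n-1,Q)$, and take $\tau$ from Proposition \ref{prop:holes}. Let $D$ be large enough for Lemma \ref{lem:sparse} and Proposition \ref{prop:lp}. The set $B$ of Lemma \ref{lem:sparse} embeds isometrically in $X_{k,D}$, so $\Lambda$ embeds quasisymmetrically in $\partial X_{k,D}$. Propositions \ref{prop:holes} and \ref{prop:lp} give
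\[
\dimAR(\partial X_{k,D})\geq p>p_{\neq0}(G_{k,D}).
\]
By Theorem \ref{thm:obstruction}, $\partial X_{k,D}$ does not have the CLP and is not quasisymmetric to a Loewner space. By Theorem \ref{thm:BK}(1), it does not attain its conformal dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $k\geq2$ and take Example \ref{ex:cyclic}, with $R_0$ large enough for Lemma \ref{lem:smooth}. Then $M_k$ and all the $M_{k,D}$ carry Riemannian metrics with sectional curvatures in $[-1-\varepsilon,-1]$. Replacing the singular metrics by these changes the boundaries only by quasisymmetries.

If $\partial X_k$ does not attain its conformal dimension, take $M=M_k$. Otherwise, by Theorem \ref{thm:BK}(1), $\partial X_k$ is quasisymmetric to a $Q$-Loewner space. Since it is an $(n-1)$-sphere, $Q\geq n-1$. Equality is excluded by Theorem \ref{thm:BK}(2) and Lemma \ref{lem:nothyp}. So Theorem \ref{thm:general} applies, and we take $M=M_{k,D}$ with $D$ large.

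In either case $\partial\widetilde M$ does not attain its conformal dimension, and hence it is not quasisymmetric to a Loewner space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Take Example \ref{ex:hexagon}. Choose $k\geq2$ with
\[
1+\frac{\log(2k-1)}{\arccosh2}>L,
\]
and let $M=M_{k,D}$ with $D\geq D_0(n,p)$. By Lemma \ref{lem:smooth}, $M$ has a Riemannian metric of negative sectional curvature. Proposition \ref{prop:lp} gives $p_{\neq0}(\pi_1M)<p$.

A branched piece of $X_{k,D}$ contains a copy of a component of $X_k\setminus\widehat G_kT$. By Lemma \ref{lem:building}, $\partial I_{6,2k}$ therefore embeds quasisymmetrically in $\partial\widetilde M$, and \eqref{eq:bourdon} gives $\dimAR(\partial\widetilde M)>L$. The CLP fails by Theorem \ref{thm:obstruction}.
\end{proof}

\end{document}
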